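\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\vrad}{vrad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sep}{\mathcal{S}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cx}{\mathbb{C}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Phase Transitions in Separability of Random Quantum States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random quantum state passes abruptly from entangled to separable as the dimension $s$ of its environment grows. For two parties of dimension $d$, Aubrun, Szarek and Ye placed this transition between constant multiples of $d^3$ and $d^3\log^2d$. We determine its location, including the leading constant: it is $(1+o(1))d^3/\Lambda$, where $\Lambda=4\min_{X>0}(1+4/X)\log(1+X)\approx12.875$. We obtain the corresponding formula for any fixed number of parties with comparable dimensions. The proof certifies each outcome by bounding a Gaussian process, indexed by the separable states in one case and by their polar set in the other. We compute both Gaussian widths and find that their product is asymptotically as small as polarity allows. This also gives the exact asymptotics of the volume radius of the set of separable states.
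\end{abstract}

\section{Introduction}
Consider $k\ge2$ quantum systems of dimensions $d_1,\dots,d_k$, coupled to an environment of dimension $s$, and put $n=d_1\cdots d_k$. If the whole is in a uniformly random pure state, then the $k$ systems are in the \emph{random induced state}
\begin{equation}\label{model}
\rho=\frac{YY^*}{\tr(YY^*)},
\end{equation}
where $Y\in\Cx^{n\times s}$ has independent standard complex Gaussian entries. A state is \emph{separable} if it is a convex combination of product states, and \emph{entangled} otherwise.

Model \eqref{model} is the standard description of a typical mixed state \cite{HLW,book}. Aubrun, Szarek and Ye \cite{ASY} proved that it has a phase transition. For $k=2$ and $d_1=d_2=d$, there is a number $s_0(d)$ such that $\rho$ is entangled with high probability when $s\le(1-\epsilon)s_0(d)$, and separable with high probability when $s\ge(1+\epsilon)s_0(d)$. Their estimate is
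\begin{equation}\label{asy}
cd^3\le s_0(d)\le Cd^3\log^2d .
\end{equation}
This leaves the following problem.
\begin{center}
\emph{Q1: Where exactly does a random state become separable?}
\end{center}
A closely related problem goes back to \.Zyczkowski, Horodecki, Sanpera and Lewenstein \cite{ZHSL}.
\begin{center}
\emph{Q2: In high dimension, what fraction of all states is separable?}
\end{center}

\subsection{Model Assumptions and Contributions}
We fix $k\ge2$, let $d=\max_id_i\to\infty$, and assume that $d_i/d\to\gamma_i\in(0,1]$. For $X\in(0,\infty)^k$, define
\begin{equation}\label{Lambda}
L(X)=\sum_{i=1}^k\gamma_i\log(1+X_i),\qquad Q(X)=2+\sum_{i=1}^k\frac4{X_i},\qquad \Lambda=\inf_XL(X)Q(X).
\end{equation}
Our contributions are as follows.
\begin{itemize}
\item We answer Q1. The critical dimension of the environment is
$$\mathscr C=\frac{n^2}{\Lambda d}.$$
In particular, $s_0(d)/d^3$ converges to a constant, which is approximately $0.0777$.
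\item We compute the Gaussian widths of the separable set and of its polar. This answers Q2 to exponential order in the dimension $n^2-1$ of the state space: the fraction of separable states is
$$\Big((e^{1/4}+o(1))\sqrt{\Lambda d/n}\Big)^{n^2-1}.$$
\end{itemize}

Our argument resembles the framework of Sun, Cui and Liu \cite{SCL} for corrupted sensing. There, a polarity principle turns the existence of a point in a cone into a uniform inequality over the polar cone. Both outcomes then become one-sided bounds on Gaussian processes, and the two bounds meet at one geometric quantity. A similar pattern holds for the cone of separable operators. On the primal side we begin with Gordon's comparison lemma, as in \cite{SCL}. On the polar side our process lacks the bilinear form used there, and a new argument is needed. We test all elements of the polar against a single explicit random measure on product states.

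\subsection{Related Works}
\subsubsection{Related Works on Random States}
The Gaussian approximation of \eqref{model}, and the reduction of Q1 to the width of the polar set, are due to \cite{ASY}. That paper bounds the width by the general $MM^*$-estimate, which causes the logarithm in \eqref{asy}. Exact thresholds are known for computable relaxations of separability, such as positivity of the partial transpose ($4d^2$, see \cite{PPT}) and realignment \cite{AN}. They are of order $d^2$ and do not locate $s_0(d)$. For Q2, the volume radius was determined up to constant factors, for fixed $k$, by Aubrun and Szarek \cite{AS}, following \cite{Szarek}. To our knowledge, the leading constants in Q1 and Q2 have not been identified before.

\subsubsection{Related Works on Gaussian Processes}
Gaussian widths govern the phase transitions of many random convex programs \cite{ALMT}. The polarity principle used in \cite{SCL} comes from \cite{OT}. A uniform bound over dual vectors also underlies a recent solution of the ellipsoid fitting conjecture \cite{MW}.

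Our primal process is a spherical spin glass. Our upper bound on its maximum follows the Kac--Rice method of \cite{ABC}, which was extended to products of spheres in \cite{McKenna,DM}. Matching lower bounds for various real models appear in \cite{Subag,Kivimae,SubagII,BS}. These results concern the maximum of a random polynomial. Q1 concerns the dual norm, which that maximum bounds from one side only.

The measure in our polar argument is a smoothed Kac--Rice weight with the determinant omitted. Its two-point function parallels Subag's second moment calculation \cite{Subag}. Isolating a linear term with the Ornstein--Uhlenbeck semigroup is familiar from $K$-convexity \cite{Pisier}. Building a feasible point from the Hermite expansion of a planted density is the idea behind pseudocalibration \cite{Barak}.

\subsection{Organization}
Section \ref{prelim} fixes notation and recalls the Gaussian tools. Section \ref{main} states the results, and Section \ref{concl} lists open directions. The proofs are in the appendices.

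\section{Preliminaries}\label{prelim}
Constants $c,C>0$ do not depend on $d$ and may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|$ for the operator norm. The symbols $o_P$ and $O_P$ refer to bounds in probability.

\subsection{Convex Geometry}
\subsubsection{Product States}
Let $\HH$ be the real space of Hermitian operators on $\Cx^{d_1}\otimes\cdots\otimes\Cx^{d_k}$, with $\ip AB=\tr(AB)$. For a tuple of unit vectors $x=(u_1,\dots,u_k)$ and $A\in\HH$, put
$$P_x=u_1u_1^*\otimes\cdots\otimes u_ku_k^*,\qquad A(x)=\ip A{P_x},\qquad \|A\|_\times=\max_x|A(x)|.$$
The operators $P_x$ span $\HH$. Their convex hull $\Sep$ is the set of separable states. The set of all states is denoted by $\DD$.

Integrals in $u$ or $x$ are taken with respect to uniform probability measures. On the unit sphere of $\Cx^D$ we have the standard formula
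\begin{equation}\label{haar}
\int\prod_{j=1}^q(u^*A_ju)\,du=\frac{1}{D(D+1)\cdots(D+q-1)}\sum_{\pi\in S_q}\ \prod_{\text{cycles }(j_1\dots j_l)\text{ of }\pi}\tr(A_{j_1}\cdots A_{j_l}).
\end{equation}

\subsubsection{The Polar Cone}
Define
$$\WW=\{T\in\HH:\ \tr T=1,\ T(x)\ge0\text{ for all }x\},\qquad \|A\|_\WW=\max_{T\in\WW}|\ip TA|.$$
Since $\tr T=n\int T(x)\,dx$, the set $\WW$ is compact, and the polar of $\cone(\Sep)$ is $-\cone(\WW)$. We call the elements of $\WW$ \emph{witnesses}.

\subsection{Geometric Measures}
Throughout, $G$ is a standard Gaussian vector in $\HH$, that is, a GUE matrix. The \emph{Gaussian width} of $\mathcal K\subset\HH$ is $\omega(\mathcal K)=\E\sup_{A\in\mathcal K}\ip GA$. The \emph{volume radius} $\vrad(\mathcal K)$ is the radius of the Euclidean ball with the same dimension and volume as $\mathcal K$.

\subsection{Tools from Gaussian Analysis}
\begin{fact}[Gordon's lemma with one outer index, or Slepian's lemma \cite{Gordon}]\label{gordon}
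Let $H,H'$ be continuous centered Gaussian processes on a compact set, with equal variances and $\E H(x)H(x')\le\E H'(x)H'(x')$ for all $x,x'$. Then $\PP\{\max H'\ge\tau\}\le\PP\{\max H\ge\tau\}$ for all $\tau$.
\end{fact}

\begin{fact}[Gaussian concentration, see {\cite[Ch.~5]{BLM}}]\label{conc}
If $f$ is an $\ell$-Lipschitz function of a standard Gaussian vector, then $\E e^{f-\E f}\le e^{\ell^2/2}$ and $\PP\{|f-\E f|\ge\tau\}\le2e^{-\tau^2/(2\ell^2)}$.
\end{fact}

\begin{fact}[Mehler's formula, see {\cite[Ch.~4]{Janson}}]\label{mehler}
For $0<r<1$, let $\mathcal M_r(y,z)$ be the joint density of two standard Gaussian vectors in $\mathbb R^N$ with cross-covariance $rI$, divided by the product of their densities. Then $\mathcal M_r=\sum_{j\ge0}r^j\mathcal M^{(j)}$. For fixed $z$, the series converges in Gaussian $L^2$, and $\mathcal M^{(j)}(\cdot,z)$ lies in the $j$-th Wiener chaos. The first terms are
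$$\mathcal M^{(0)}=1,\qquad \mathcal M^{(1)}=\ip yz,\qquad \mathcal M^{(2)}=\tfrac12\big(\ip yz^2-|y|^2-|z|^2+N\big).$$
\end{fact}

\section{Main Results}\label{main}
\subsection{Phase Transition of Separability}
We first express separability as a uniform inequality over the polar set. We also record two bounds that control perturbations of this inequality.

\begin{lemma}[Conditions for separability and entanglement]\label{polar}
Let $Z=\sqrt s\,(n\rho-I)$. The state $\rho$ is separable if and only if
\begin{equation}\label{criterion}
\sqrt s+\min_{T\in\WW}\ip TZ\ge0 .
\end{equation}
Moreover, every $A\in\HH$ satisfies
\begin{align}
\|A\|_\WW&\le(2d+1)^{k-1}\|A\|_\times,\label{design}\\
\|A\|_\WW&\le2^{k/2-1}\|A\|_F.\label{gb}
\end{align}
\end{lemma}

Criterion \eqref{criterion} is the usual witness criterion \cite{HHH}, and \eqref{gb} restates a theorem of Gurvits and Barnum \cite{GB}. Our first theorem determines when \eqref{criterion} holds.

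\begin{theorem}[Phase transition of separability]\label{thm1}
Consider model \eqref{model} with $k\ge2$ fixed and $d_i/d\to\gamma_i\in(0,1]$. Let $\mathscr C=n^2/(\Lambda d)$, and fix $\epsilon\in(0,1)$. If
$$s\ge(1+\epsilon)\mathscr C,$$
then $\rho$ is separable with probability tending to one. If
$$s\le(1-\epsilon)\mathscr C,$$
then $\rho$ is entangled with probability tending to one.
\end{theorem}

\begin{remark}[Relation to existing results]
Theorem \ref{thm1} replaces \eqref{asy} by $s_0(d)=(1+o(1))d^3/\Lambda$. The order $d^3$ alone already follows from \eqref{design} and a net argument. Inequality \eqref{design} is an elementary consequence of the standard inversion formula for $2$-designs, and we claim no novelty for it. It loses a constant factor, so we use it only for error terms.
\end{remark}

\subsubsection{How to evaluate the critical point $\mathscr C$?}
The infimum in \eqref{Lambda} is attained (Lemma \ref{attained}). Suppose that all local dimensions equal $d$. The function $\ell\mapsto1/(e^\ell-1)$ is convex, so for a given value of $L$, the smallest $Q$ has equal coordinates. With $p=2k$, this gives
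$$\Lambda=p\min_{X>0}\Big(1+\frac pX\Big)\log(1+X)=\frac{(X_p+p)^2}{1+X_p},\qquad\text{where}\quad\log(1+X_p)=\frac{X_p(X_p+p)}{p(1+X_p)}.$$
The positive root $X_p$ is unique, because the difference of the two sides vanishes at $0$ and has derivative $X(p-2-X)/(p(1+X)^2)$. The number $\sqrt{\Lambda/p}$ is the ground state energy of the spherical pure $p$-spin model \cite{ABC}. For two parties,
$$X_4\approx4.116,\qquad\Lambda\approx12.875,\qquad\mathscr C\approx0.0777\,d^3 .$$
The formula is not meant for small $d$: it exceeds the partial transpose threshold $4d^2$ only when $d\ge52$.

\subsection{Relationship between the Separable Set and Its Polar}
Theorem \ref{thm1} rests on the following computation.

\begin{theorem}[Widths of the primal and polar sets]\label{thm2}
Under the assumptions of Theorem \ref{thm1},
$$\omega(\Sep)=(1+o(1))\sqrt{\Lambda d},\qquad\omega(\WW)=(1+o(1))\frac n{\sqrt{\Lambda d}}.$$
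\end{theorem}

Polarity alone gives $\omega(\Sep)\omega(\WW)\ge n-2/n$, and Theorem \ref{thm2} shows that this is asymptotically an equality. Consequently, the simplest witness, a multiple of $(\max_xG(x))I-G$, is asymptotically optimal. In addition, the boundary of $\Sep$ is at nearly the same distance from $I/n$ as its supporting hyperplane, in most directions. This determines the volume.

\begin{theorem}[Volume of the separable states]\label{thm3}
Under the assumptions of Theorem \ref{thm1},
$$\vrad(\Sep)=(1+o(1))\frac{\sqrt{\Lambda d}}n,\qquad\Big(\frac{\vol\Sep}{\vol\DD}\Big)^{1/(n^2-1)}=(e^{1/4}+o(1))\sqrt{\frac{\Lambda d}n}.$$
\end{theorem}

For two parties of dimension $d$, the last quantity is approximately $4.607/\sqrt d$. Its order was found in \cite{AS}.

\section{Conclusion and Future Directions}\label{concl}
We have located the separability transition of random induced states by bounding the Gaussian widths of the separable set and its polar, and showing that the two bounds meet. Two questions remain.
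\begin{itemize}
\item Transition window: our estimates give the leading term of the critical point. Its second-order term and the exact width of the window are not determined here.
\item Other regimes: we require a fixed number of parties with comparable dimensions. The case of many qubits, and the case where one dimension stays bounded, are not covered.
\end{itemize}

\appendices
\section{Proofs of Lemma \ref{polar} and Theorem \ref{thm1}}
The proof of Theorem \ref{thm1} uses Theorem \ref{thm2}, which is proved independently in Appendix \ref{appB}. Auxiliary results are collected in Appendix \ref{aux}.

\subsection{Proof of Lemma \ref{polar}}
\begin{proof}
The cone generated by $\Sep$ is closed and convex. By the bipolar theorem, $\rho\in\Sep$ if and only if $\ip T\rho\ge0$ for all $T\in\WW$. Since $n\sqrt s\ip T\rho=\sqrt s+\ip TZ$, this is \eqref{criterion}.

By \eqref{haar}, every Hermitian $B$ on $\Cx^D$ satisfies $B=D\int((D+1)uu^*-I)(u^*Bu)\,du$. Apply this to the first $k-1$ factors of $T\in\WW$:
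$$T=\frac n{d_k}\int\bigotimes_{i<k}\big((d_i+1)u_iu_i^*-I\big)\otimes T_u\,du_1\cdots du_{k-1},$$
where $T_u$ is defined by $v^*T_uv=T(u_1,\dots,u_{k-1},v)$. The operator $T_u$ is positive semidefinite, and $(n/d_k)\int\tr T_u=1$. Each $(d_i+1)u_iu_i^*-I$ is a signed combination of pure states with total absolute weight at most $2d+1$. Hence $T$ is a signed mixture of the $P_x$ with total absolute weight at most $(2d+1)^{k-1}$, which proves \eqref{design}.

Finally, if $\|A\|_F\le2^{1-k/2}$, then $\ip T{I\pm A}\ge0$ by Fact \ref{ball}. This proves \eqref{gb}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
\begin{proof}
By passing to subsequences, we may assume that $s/n\to\infty$ or that $s=O(n)$.

\textbf{Step 1: Problem reduction.} Suppose that $s/n\to\infty$. We have $\tr(YY^*)=ns(1+O_P((ns)^{-1/2}))$. By Fact \ref{wishart}, both $Z/\sqrt n$ and $G/\sqrt n$ have bounded norm with probability tending to one, and both spectral distributions tend to the semicircle law.

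Both matrices are unitarily invariant. We may therefore write $Z=U\diag(\lambda)U^*$ and $G=U\diag(\lambda')U^*$, with ordered spectra and a common Haar unitary $U$ independent of them. Under this coupling,
$$\|Z-G\|_F=o_P(n),\qquad\|Z-G\|=O_P(\sqrt n),\qquad\tr(Z-G)=O_P(\sqrt n).$$
Apply Lemma \ref{net}(b) to the traceless part of $Z-G$, conditionally on the spectra. Since $n\ge cd^2$, it gives $\|Z-G\|_\times=o_P(\sqrt d)$. By \eqref{design},
\begin{equation}\label{couple}
\|Z-G\|_\WW=o_P(d^{k-1/2})=o_P(\sqrt{\mathscr C}).
\end{equation}

\textbf{Step 2: Evaluate the minimum over the polar set.} By \eqref{gb}, $\min_{T\in\WW}\ip TG$ is a $2^{k/2-1}$-Lipschitz function of $G$. Its mean is $-\omega(\WW)$. Fact \ref{conc}, Theorem \ref{thm2} and \eqref{couple} yield
$$\min_{T\in\WW}\ip TZ=-(1+o_P(1))\sqrt{\mathscr C}.$$
Both assertions now follow from \eqref{criterion} when $s/n\to\infty$.

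\textbf{Step 3: Complete the proof.} If $s=O(n)$, then $s=o(\mathscr C)$, and we must show entanglement. Put $\Delta=\rho-I/n$. Fact \ref{wishart} gives $\|\Delta\|_F^2=(1+o_P(1))/s$ and $\|\Delta\|=O_P(1/s)$. By Lemma \ref{net}(b),
$$\|\Delta\|_\times=O_P\Big(\frac{\sqrt{ds}+d}{ns}\Big)=o_P(1/s).$$
The operator $T=\|\Delta\|_\times I-\Delta$ is nonnegative on product states. However, $\ip T\rho=\|\Delta\|_\times-\|\Delta\|_F^2$ is negative with probability tending to one.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{appB}
Let $G^\circ$ be the traceless part of $G$. Put $h^\circ=\max_xG^\circ(x)$ and $g^\circ=\max_{T\in\WW}\ip T{-G^\circ}$. These variables are nonnegative, with means $\omega(\Sep)$ and $\omega(\WW)$. The operator $h^\circ I-G^\circ$ belongs to $\cone(\WW)$ and has trace $nh^\circ$. Therefore $\|G^\circ\|_F^2\le nh^\circ g^\circ$. The Cauchy--Schwarz inequality and $\operatorname{Var}\|G^\circ\|_F\le1$ give
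$$n\,\omega(\Sep)\,\omega(\WW)\ge(\E\|G^\circ\|_F)^2\ge n^2-2 .$$
It thus suffices to prove the two upper bounds
\begin{equation}\label{two}
\omega(\Sep)\le(1+o(1))\sqrt{\Lambda d},\qquad\omega(\WW)\le(1+o(1))\frac n{\sqrt{\Lambda d}}.
\end{equation}

\subsection{Primal Case}
\begin{proof}[Proof of the first bound in \eqref{two}]
\textbf{Step 1: Problem reduction.} The process $G(x)$ has covariance $\prod_i|u_i^*u_i'|^2$. Identify $\Cx^{d_i}$ with $\mathbb R^{2d_i}$. Let $H(x)$ be the contraction of a real standard Gaussian tensor with $\bigotimes_i(u_i\otimes u_i)$. Its covariance is $\prod_i(\operatorname{Re}u_i^*u_i')^2$, and both processes have variance one. Put $h_*=\sqrt\Lambda$. By Facts \ref{gordon} and \ref{conc}, it is enough to show that for each $\eta>0$,
\begin{equation}\label{goalH}
\PP\{\max H\ge(h_*+\eta)\sqrt d\}\to0 .
\end{equation}
The net argument of Lemma \ref{net} applies equally to $H$. It gives $\max H\le C\sqrt d$ with probability tending to one.

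\textbf{Step 2: Count critical points.} Fix a point, and choose real coordinates $z_1,z_2,\dots$ in each factor so that this point is the first basis vector. Then $H$ has independent standard Gaussian coefficients with respect to products of the monomials $z_j^2$ and $\sqrt2z_jz_l$, $j<l$. Substituting $z_1^2=1-\sum_{j>1}z_j^2$ gives the following description at that point, in dimension $N=\sum_i(2d_i-1)$.

The gradient has law $\mathcal N(0,2I_N)$, and the Hessian is $B-2HI_N$. The value $H$, the gradient and $B$ are independent. The symmetric matrix $B$ has independent centered Gaussian entries on and above the diagonal. Their variance is $2$ off the diagonal within a factor, and $4$ otherwise.

Use Fact \ref{profile} with $\beta_i=2\gamma_i$ and $V_{ij}=4-2\delta_{ij}$, and put $y_i(h)=4\gamma_im_i(2h)$. These are the power series in $1/h$ determined by
\begin{equation}\label{dyson}
y_i=\frac{4\gamma_i+y_i(2\sum_jy_j-y_i)}{2h},\qquad\text{and}\qquad\int\frac{\nu(d\lambda)}{2h-\lambda}=\frac12\sum_iy_i(h).
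\end{equation}
Define
$$\Theta(h)=\sum_i\gamma_i\log\frac e{4\gamma_i}-\frac{h^2}2+\int\log|2h-\lambda|\,\nu(d\lambda).$$
In Step 3 we show that, for some $\mu>0$,
\begin{equation}\label{thetaneg}
\operatorname{supp}\nu\subset[-2h_*,2h_*],\qquad\Theta(h)\le-\mu(h-h_*)\quad\text{for }h>h_* .
\end{equation}

By the Kac--Rice formula \cite[Ch.~6]{AW}, the expected number of critical points with $H/\sqrt d\in[h_*+\eta,C]$ is
\begin{equation}\label{kr}
\Big(\frac d{4\pi}\Big)^{N/2}\prod_i\vol(\mathbb S^{2d_i-1})\int_{h_*+\eta}^C\sqrt{\frac d{2\pi}}\,e^{-dh^2/2}\,\E\big|\det(2hI-B/\sqrt d)\big|\,dh .
\end{equation}
The factor before the integral is $\exp(d\sum_i\gamma_i\log(e/(4\gamma_i))+o(d))$.

For $\tau>0$, let $f(\lambda)=\frac12\log((2h-\lambda)^2+\tau^2)$. The absolute determinant is at most $\exp\tr f(B/\sqrt d)$. By the Hoffman--Wielandt inequality, this trace is a $(C/\tau)$-Lipschitz function of the underlying standard Gaussians. Facts \ref{conc} and \ref{profile} therefore bound the expected absolute determinant by $\exp(d\int f\,d\nu+o(d))$, uniformly over the range of $h$. Taking $\tau$ small and using \eqref{thetaneg}, we see that \eqref{kr} is at most $e^{-\mu\eta d/2}$ for large $d$. This proves \eqref{goalH}.

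\textbf{Step 3: Complete the proof.} It remains to verify \eqref{thetaneg}. Let
$$F(h,y)=-\frac12\Big(h-\sum_iy_i\Big)^2+\sum_i\Big(\frac{y_i^2}4-\gamma_i+\gamma_i\log\frac{4\gamma_i}{y_i^2}\Big).$$
For positive $y$, the system in \eqref{dyson} is equivalent to $\nabla_yF=0$.

Let $X$ minimize \eqref{Lambda}, and set $\mu=2\sqrt{L(X)/Q(X)}$ and $y_i^*=2\mu/X_i$. Stationarity of $LQ$ reads $\gamma_iX_i^2/(1+X_i)=\mu^2$. Also $h_*=\mu Q(X)/2$. Hence
$$\frac{4\gamma_i}{(y_i^*)^2}=1+X_i,\qquad h_*-\sum_iy_i^*=\mu .$$
These identities give $\nabla_yF(h_*,y^*)=0$ and $F(h_*,y^*)=L(X)-\mu^2Q(X)/4=0$.

The right side of the system in \eqref{dyson} has nonnegative coefficients. For $h\ge h_*$, its iterates started from zero stay below $y^*$ and increase to the sum of the series $y(h)$. Thus the series converges and $0<y(h)\le y^*$. Convergence at $h_*$ bounds the moments of $\nu$ and proves the claim about its support.

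For $h>h_*$, both $\Theta(h)$ and $F(h,y(h))$ have derivative $-h+\sum_iy_i(h)\le-\mu$. Their difference vanishes at infinity, since $y_i(h)=2\gamma_i/h+O(h^{-3})$. So they coincide.

Finally, consider $F(h_*,\cdot)$ on the segment from $y(h_*)$ to $y^*$. The direction of this segment has nonnegative coordinates, so the derivative along it is concave. That derivative vanishes at both ends and is therefore nonnegative. Hence $F(h_*,y(h_*))\le F(h_*,y^*)=0$, and \eqref{thetaneg} follows.
\end{proof}

\subsection{Polar Case}
\begin{proof}[Proof of the second bound in \eqref{two}]
Fix $\delta\in(0,1)$, and put
$$t=1-\delta,\qquad w^2=(1-\delta)\Lambda d .$$
Constants may now depend on $\delta$.

\textbf{Step 1: Problem reduction.} For $x=(u_1,\dots,u_k)$ and $\zeta\perp u_i$, let $E_i(\zeta)$ be obtained from $P_x$ by replacing its $i$-th factor with $(\zeta u_i^*+u_i\zeta^*)/\sqrt2$. Each $E_i$ is a real-linear isometry. Their ranges are orthogonal to each other and to $P_x$. Let $\TT_x$ be the span of $P_x$ and these ranges, and let $\Pi_x$ be the projection onto $\TT_x$. Using the Mehler kernel of $\TT_x$, define
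$$W_x=\mathcal M_{\sqrt t}(\Pi_xG,\,wP_x),\qquad M=\int W_xP_x\,dx .$$
The weight $W_x$ favors points where $G(x)$ is close to $w$ and the gradient is small. It is positive, so $\ip TM\ge0$ for every $T\in\WW$.

Let $M=\sum_jM_j$ be the chaos expansion given by Fact \ref{mehler}, and write $M_{\ge J}=\sum_{j\ge J}M_j$. Then
$$M_0=\frac In,\qquad M_1=\sqrt t\,w\int G(x)P_x\,dx .$$
Let $\HH_0\subset\HH$ be the tensor product of the $k$ spaces of traceless Hermitian matrices. Let $\Pi_0$ be the projection onto $\HH_0$, and put $G_0=\Pi_0G$. A bar over $M$ or its components denotes conditional expectation given $G_0$. By \eqref{haar},
$$\bar M_1=\alpha G_0,\qquad\alpha=\frac{\sqrt t\,w}{\prod_id_i(d_i+1)}=(1-\delta+o(1))\frac{\sqrt{\Lambda d}}{n^2}.$$
Almost surely, $\ip T{\bar M}\ge0$ for all $T\in\WW$. Consequently,
$$\alpha\max_{T\in\WW}\ip T{-G_0}\le\frac1n+\|\bar M_{\ge2}\|_\WW .$$

The variance of $(G-G_0)(x)$ is $1-\prod_i(1-1/d_i)=O(1/d)$. Lemma \ref{net}(a) and \eqref{design} give $\E\|G-G_0\|_\WW=O(d^{k-1})$. Therefore
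\begin{equation}\label{reduce}
\omega(\WW)\le\frac1\alpha\Big(\frac1n+\E\|\bar M_{\ge2}\|_\WW\Big)+O(d^{k-1}).
\end{equation}
Our task is to show that $\E\|\bar M_{\ge2}\|_\WW=o(1/n)$.

\textbf{Step 2: Compute the two-point function.} For independent uniform $x,x'$, set
$$a_i=|u_i^*u_i'|^2,\qquad\xi=\ip{P_x}{P_{x'}}=\prod_ia_i,\qquad b_i=\xi/a_i,\qquad\Psi_t=\E_G[W_xW_{x'}].$$
The $a_i$ are independent, with densities $(d_i-1)(1-a_i)^{d_i-2}$ on $(0,1)$.

After changing phases, write $u_i'=r_iu_i+q_ie_i$, where $r_i=\sqrt{a_i}$, $q_i=\sqrt{1-a_i}$, and $e_i\perp u_i$ is a unit vector. Let $U_i$ be the reflection with $U_iu_i=u_i'$ and $U_ie_i=q_iu_i-r_ie_i$ that fixes $\{u_i,e_i\}^\perp$. Conjugation by $\bigotimes_iU_i$ is an orthogonal involution $\mathcal R$ of $\HH$. It exchanges $\TT_x$ with $\TT_{x'}$, and $P_x$ with $P_{x'}$. Let $K=\Pi_x\mathcal R\Pi_x$, a symmetric contraction on $\TT_x$.

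Take independent standard Gaussians $g,g'$ in $\TT_x$, and consider the pair
$$\sqrt t\,\Pi_xG+\sqrt{1-t}\,g,\qquad\sqrt t\,\mathcal R\Pi_{x'}G+\sqrt{1-t}\,g'.$$
These are standard Gaussian vectors with cross-covariance $tK$. Conditioning on $G$ shows that $\Psi_t$ is their joint density at $(wP_x,wP_x)$, divided by the product of their densities. Hence
\begin{equation}\label{psi}
\Psi_t=\det(I-t^2K^2)^{-1/2}\exp\Big(w^2\big[1-\ip{P_x}{(I+tK)^{-1}P_x}\big]\Big).
\end{equation}

To find $K$, work in one factor and put $S(\zeta)=(\zeta u^*+u\zeta^*)/\sqrt2$. Direct multiplication gives
\begin{gather*}
\ip{uu^*}{Uuu^*U}=r^2,\qquad\ip{S(\zeta)}{Uuu^*U}=\sqrt2\,rq\operatorname{Re}(e^*\zeta),\\
\ip{S(\zeta)}{US(\zeta')U}=q^2\operatorname{Re}\big((e^*\zeta)(e^*\zeta')\big)+r\operatorname{Re}(\zeta^*U\zeta').
\end{gather*}
Thus $K$ splits into three kinds of blocks.
\begin{itemize}
\item On $\{E_i(\zeta):\zeta\perp u_i,e_i\}$, which has real dimension $2(d_i-2)$, it equals $r_ib_i$ times the identity.
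\item On the line through $E_i(\sqrt{-1}\,e_i)$, it equals $-b_i$.
\item In the orthonormal system $P_x,E_1(e_1),\dots,E_k(e_k)$, it equals
$$\xi\,vv^{\mathsf T}-\diag(0,b_1,\dots,b_k),\qquad v=\big(1,\sqrt2q_1/r_1,\dots,\sqrt2q_k/r_k\big).$$
\end{itemize}
By the Sherman--Morrison formula, the square bracket in \eqref{psi} is $1/Q_t$, where
\begin{equation}\label{Qt}
Q_t=\frac1{t\xi}+1+\sum_i\frac{2(1-a_i)}{a_i(1-tb_i)}.
\end{equation}
The last two kinds of blocks have total dimension $2k+1$. It follows that
\begin{equation}\label{psibound}
\Psi_t\le(1-t^2)^{-k-1/2}\,e^{w^2/Q_t}\prod_i(1-t^2a_ib_i^2)^{-(d_i-2)}.
\end{equation}

\textbf{Step 3: Exclude large overlaps.} This step is where $\Lambda$ enters. Define
$$X_i=\frac{a_i(1-t^2b_i^2)}{1-a_i},\qquad\text{so that}\qquad1+X_i=\frac{1-t^2a_ib_i^2}{1-a_i}.$$
Let $\phi(a)=a^{-1/2}-a^{1/2}=2\sinh(\frac12\log\frac1a)$. From \eqref{Lambda}, \eqref{Qt} and $1+tb_i\ge2\sqrt{tb_i}$, we obtain
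$$Q_t-Q(X)=\frac1{t\xi}-1-\sum_i\frac{2(1-a_i)}{a_i(1+tb_i)}\ge\frac{\phi(t\xi)-\sum_i\phi(a_i)}{\sqrt{t\xi}}\ge0 .$$
The last inequality holds because $\sinh$ is increasing and superadditive on $[0,\infty)$. Hence
$$\frac{w^2}{Q_t}\le\frac{w^2}{Q(X)}\le\frac{w^2L(X)}\Lambda=(1-\delta)\,d\,L(X).$$

Put $a_{\max}=\max_ia_i$. Since $X_i\ge(1-t^2)a_i$, we have $L(X)\ge ca_{\max}$. For large $d$ we also have $d_i-2\ge(1-\delta/2)\gamma_id$. Multiplying \eqref{psibound} by the density of the overlaps now gives
\begin{equation}\label{large}
\Psi_t\prod_i(d_i-1)(1-a_i)^{d_i-2}\le Cd^ke^{-\delta dL(X)/2}\le Cd^ke^{-cda_{\max}} .
\end{equation}

\textbf{Step 4: Bound the higher-order terms.} We claim that for each fixed $J\ge1$,
\begin{equation}\label{tail}
\E\|M_{\ge J}\|_F^2\le Cd^{-k-J(k-1)}.
\end{equation}
Keep $w$ fixed and regard $\Psi_t$ as a function of $t$. By Fact \ref{mehler} and orthogonality of the chaoses, $\Psi_t=\sum_jt^j\Psi^{(j)}$ and
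\begin{equation}\label{parseval}
\E\|M_{\ge J}\|_F^2=\iint\xi\sum_{j\ge J}t^j\Psi^{(j)}\,dx\,dx' .
\end{equation}

Let $\theta=a_{\max}^{k-1}(1+da_{\max})$. The block description of $K$ gives
$$\|K\|\le Ca_{\max}^{k-1},\qquad\|K\|_F^2\le Ca_{\max}^{2k-2}(1+da_{\max})\le C\theta^2,\qquad w^2\xi\le C\theta .$$
Replace $t$ in \eqref{psi} by a complex number $z$ with $|z|\le c_0/\theta$, where $c_0$ is a small constant. The determinant factor is then analytic and bounded. So is the exponent, which equals
$$\frac{w^2z\xi}{1+z\xi+2z\sum_ib_i(1-a_i)/(1-zb_i)}.$$
Cauchy's estimate yields $|\Psi^{(j)}|\le C(\theta/c_0)^j$ for all $j$ and almost all $x,x'$.

If $a_{\max}\le d^{-2/3}$, then $\theta\le2d^{-1/3}$, and the sum in \eqref{parseval} is at most $C\theta^J$ in absolute value. All moments of $da_{\max}$ are bounded. This region therefore contributes at most $C\E[a_{\max}^k\theta^J]\le Cd^{-k-J(k-1)}$.

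If $a_{\max}>d^{-2/3}$, the sum is at most $\Psi_t+Cd^J$ in absolute value. This region has probability at most $Ce^{-cd^{1/3}}$. Together with \eqref{large}, this shows that its contribution is smaller than any power of $1/d$. The claim \eqref{tail} follows.

Recall that $n$ is of order $d^k$. By \eqref{gb}, Jensen's inequality and \eqref{tail},
\begin{equation}\label{most}
\E\|\bar M_{\ge2}\|_\WW=o(1/n)\quad\text{if }k\ge3,\qquad\E\|\bar M_{\ge3}\|_\WW=o(1/n)\quad\text{if }k=2 .
\end{equation}

\textbf{Step 5: Bound the quadratic term for two parties.} Let $k=2$. Here \eqref{tail} gives only $\E\|\bar M_2\|_F=O(d^{-2})$. We show that $\E\|\bar M_2\|_\WW=O(d^{-5/2})$.

First write $\bar M_2-\Pi_0\bar M_2=A_1\otimes I+I\otimes A_2$ with $\tr A_2=0$. The two summands are orthogonal. Both partial traces of a witness are states, so
\begin{equation}\label{local}
\E\|\bar M_2-\Pi_0\bar M_2\|_\WW\le\E(\|A_1\|+\|A_2\|)\le Cd^{-1/2}\E\|\bar M_2\|_F=O(d^{-5/2}).
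\end{equation}

Next we compute $\Pi_0\bar M_2$. By Fact \ref{mehler} and local unitary invariance, up to a multiple of $I$,
$$\bar M_2=\frac t2\int\big(w^2G_0(x)^2-\|\Pi_xG_0\|_F^2\big)P_x\,dx .$$
For $x=(u,v)$, define matrices $G_v$ and $G_u$ by $G_0(x)=u^*G_vu=v^*G_uv$. The definition of $\TT_x$ gives
$$\|\Pi_xG_0\|_F^2=2|G_vu|^2+2|G_uv|^2-3G_0(x)^2 .$$
Let $A\in\HH_0$, and define $A_v$ in the same way. Write $[D]=D(D+1)(D+2)$, let $\Gamma$ denote partial transposition, and put $R=G_0^2+((G_0^\Gamma)^2)^\Gamma$. All partial traces of $A$ and $G_0$ vanish, so \eqref{haar} gives
\begin{gather*}
\int A(x)G_0(x)^2\,du=\frac{2\tr(A_vG_v^2)}{[d_1]},\qquad\int A(x)|G_vu|^2\,du=\frac{(d_1+2)\tr(A_vG_v^2)}{[d_1]},\\
\int\tr(A_vG_v^2)\,dv=\frac{\ip AR}{[d_2]}.
\end{gather*}
In the last identity, the two terms of $R$ come from the two $3$-cycles. The same identities hold with the parties exchanged, and with the same $R$. Therefore
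$$\Pi_0\bar M_2=\kappa\,\Pi_0R,\qquad\kappa=\frac{t(w^2-d_1-d_2-1)}{[d_1][d_2]}=O(d^{-5}).$$

The variable $(G_0^2)(x)=|G_0(u\otimes v)|^2$ is a Gaussian quadratic form of rank at most $2n$ and norm at most one. Its mean $\sigma$ does not depend on $x$. Bernstein's inequality and Lemma \ref{net}(a) give
$$\E\|G_0^2-\sigma I\|_\times\le C(\sqrt{nd}+d)\le Cd^{3/2}.$$
The map $\Gamma$ preserves both the law of $G_0$ and the norm $\|\cdot\|_\times$, so the second term of $R$ obeys the same bound. The projection $\Pi_0$ subtracts the average of $A(x)$ over each variable in turn. Hence $\Pi_0I=0$ and $\|\Pi_0A\|_\times\le4\|A\|_\times$ for all $A\in\HH$. Now \eqref{design} yields
\begin{equation}\label{quad}
\E\|\Pi_0\bar M_2\|_\WW\le C\,d^{-5}\cdot d\cdot d^{3/2}=O(d^{-5/2}).
\end{equation}

\textbf{Step 6: Complete the proof.} By \eqref{most}, \eqref{local} and \eqref{quad}, we have $\E\|\bar M_{\ge2}\|_\WW=o(1/n)$ for every $k\ge2$. Substituting into \eqref{reduce} gives
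$$\omega(\WW)\le\frac{1+o(1)}{1-\delta}\cdot\frac n{\sqrt{\Lambda d}}.$$
Since $\delta$ is arbitrary, this proves the second bound in \eqref{two}, and with it Theorem \ref{thm2}.
\end{proof}

\section{Proof of Theorem \ref{thm3}}
\begin{proof}
The set $\Sep-I/n$ is a convex body in the space of traceless operators, which has dimension $n^2-1$. Urysohn's inequality \cite{Pisier} and Theorem \ref{thm2} give
$$\vrad(\Sep)\le\frac{\omega(\Sep)}{\E\|G^\circ\|_F}=(1+o(1))\frac{\sqrt{\Lambda d}}n .$$

By the witness criterion, the radial function of this body in the uniform direction $G^\circ/\|G^\circ\|_F$ is $r=\|G^\circ\|_F/(ng^\circ)$, with $g^\circ$ as in Appendix \ref{appB}. Theorem \ref{thm2}, \eqref{gb} and Fact \ref{conc} show that $r=(1+o_P(1))\sqrt{\Lambda d}/n$. Integration in polar coordinates gives
$$\vrad(\Sep)=\big(\E r^{n^2-1}\big)^{1/(n^2-1)}\ge2^{-1/(n^2-1)}\operatorname{median}(r)=(1-o(1))\frac{\sqrt{\Lambda d}}n .$$
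The formula for the volume ratio follows from Fact \ref{voldens}.
\end{proof}

\section{Auxiliary Lemmas and Facts}\label{aux}
\begin{lemma}\label{attained}
The infimum in \eqref{Lambda} is attained in $(0,\infty)^k$. In particular, $\Lambda>0$.
\end{lemma}
\begin{proof}
The product $LQ$ tends to infinity if some $X_i\to\infty$, or if some coordinate tends to zero while another stays away from zero. Put $b=\sum_i\sqrt{\gamma_i}$. As $X\to0$, the Cauchy--Schwarz inequality gives $\liminf LQ\ge4b^2$. At $X_i=\eta/\sqrt{\gamma_i}$, however,
$$LQ=4b^2-2(k-1)b\eta+O(\eta^2),$$
which is less than $4b^2$ for small $\eta>0$. So a minimizing sequence stays in a compact subset of $(0,\infty)^k$.
\end{proof}

\begin{lemma}\label{net}
(a) Let $A\in\HH$ be random, and suppose that $\PP\{|A(x)|>\sigma_1\sqrt y+\sigma_2y\}\le2e^{-y}$ for all $x$ and all $y>0$. Then $\E\|A\|_\times\le C(\sigma_1\sqrt d+\sigma_2d)$.

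(b) If $B\in\HH$ is deterministic and traceless, and $U$ is a Haar unitary on $\Cx^n$, then
$$\E\|UBU^*\|_\times\le\frac Cn\big(\sqrt d\,\|B\|_F+d\,\|B\|\big).$$
\end{lemma}
\begin{proof}
Replacing $u_i$ by $u_i'$ changes $A(x)$ by at most $2|u_i-u_i'|\,\|A\|_\times$. Take a $1/(4k)$-net of each sphere. The product of these nets has at most $e^{Cd}$ points, and $\|A\|_\times$ is at most twice the maximum of $|A(x)|$ over it. A union bound proves (a).

For (b), let $g$ be a standard complex Gaussian vector in $\Cx^n$. Then $n(UBU^*)(x)$ has the law of $\E[g^*Bg\mid g/|g|]$. By Jensen's inequality, its moment generating function is at most that of the centered quadratic form $g^*Bg$. Bernstein's bound gives the hypothesis of (a) with $\sigma_1=C\|B\|_F/n$ and $\sigma_2=C\|B\|/n$.
\end{proof}

\begin{fact}[Separable ball \cite{GB}]\label{ball}
If $A\in\HH$ and $\|A\|_F\le2^{1-k/2}$, then $I+A\in\cone(\Sep)$.
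\end{fact}

\begin{fact}[Wishart and GUE spectra, see \cite{BY} and {\cite[Ch.~6]{book}}]\label{wishart}
As $n\to\infty$, we have $\|Y\|=O_P(\sqrt n+\sqrt s)$ and $\tr((YY^*)^2)=(1+o_P(1))ns(n+s)$. If $s/n\to\infty$, then $(YY^*-sI)/\sqrt{ns}$ has norm at most $C$ with probability tending to one, and its spectral distribution converges in probability to the semicircle law on $[-2,2]$. The same two properties hold for $G/\sqrt n$.
\end{fact}

\begin{fact}[Wigner matrices with a block variance profile \cite{Shl,AZ}]\label{profile}
Let $B$ be real symmetric, with independent centered Gaussian entries on and above the diagonal. Suppose that its indices form $k$ groups of sizes $(\beta_i+o(1))d$, that off-diagonal entries in block $(i,j)$ have variance $V_{ij}$, and that the diagonal variances are bounded. Then $d^{-1}\E\tr((B/\sqrt d)^q)$ converges to the $q$-th moment $\nu_q$ of a compactly supported symmetric measure $\nu$. Moreover,
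$$\sum_{q\ge0}\nu_qz^{-q-1}=\sum_i\beta_im_i(z),$$
where the $m_i$ are the power series in $1/z$ determined by $zm_i=1+m_i\sum_jV_{ij}\beta_jm_j$.
\end{fact}

\begin{fact}[Volume of the state space \cite{ZS,Szarek}]\label{voldens}
As $n\to\infty$, $\vrad(\DD)=(e^{-1/4}+o(1))/\sqrt n$.
\end{fact}

\begin{thebibliography}{99}
\bibitem{HLW} P. Hayden, D. Leung, and A. Winter, ``Aspects of generic entanglement,'' \emph{Comm. Math. Phys.}, vol. 265, 2006.
\bibitem{book} G. Aubrun and S. Szarek, \emph{Alice and Bob Meet Banach}. Amer. Math. Soc., 2017.
\bibitem{ASY} G. Aubrun, S. Szarek, and D. Ye, ``Entanglement thresholds for random induced states,'' \emph{Comm. Pure Appl. Math.}, vol. 67, 2014.
\bibitem{ZHSL} K. \.Zyczkowski, P. Horodecki, A. Sanpera, and M. Lewenstein, ``Volume of the set of separable states,'' \emph{Phys. Rev. A}, vol. 58, 1998.
\bibitem{SCL} Z. Sun, W. Cui, and Y. Liu, ``Phase transitions in recovery of structured signals from corrupted measurements,'' arXiv:2101.00599, 2021.
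\bibitem{PPT} G. Aubrun, ``Partial transposition of random states and non-centered semicircular distributions,'' \emph{Random Matrices Theory Appl.}, vol. 1, 2012.
\bibitem{AN} G. Aubrun and I. Nechita, ``Realigning random states,'' \emph{J. Math. Phys.}, vol. 53, 2012.
\bibitem{AS} G. Aubrun and S. Szarek, ``Tensor products of convex sets and the volume of separable states on $N$ qudits,'' \emph{Phys. Rev. A}, vol. 73, 2006.
\bibitem{Szarek} S. Szarek, ``Volume of separable states is super-doubly-exponentially small in the number of qubits,'' \emph{Phys. Rev. A}, vol. 72, 2005.
\bibitem{ALMT} D. Amelunxen, M. Lotz, M. McCoy, and J. Tropp, ``Living on the edge: Phase transitions in convex programs with random data,'' \emph{Inf. Inference}, vol. 3, 2014.
\bibitem{OT} S. Oymak and J. Tropp, ``Universality laws for randomized dimension reduction, with applications,'' \emph{Inf. Inference}, vol. 7, 2018.
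\bibitem{MW} T. Misiakiewicz and G. Wen, ``The sharp SAT/UNSAT phase transition in random ellipsoid fitting,'' arXiv:2608.10184, 2026.
\bibitem{ABC} A. Auffinger, G. Ben Arous, and J. \v{C}ern\'y, ``Random matrices and complexity of spin glasses,'' \emph{Comm. Pure Appl. Math.}, vol. 66, 2013.
\bibitem{McKenna} B. McKenna, ``Complexity of bipartite spherical spin glasses,'' \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, vol. 60, 2024.
\bibitem{DM} S. Dartois and B. McKenna, ``Injective norm of real and complex random tensors I: From spin glasses to geometric entanglement,'' preprint, 2024.
\bibitem{Subag} E. Subag, ``The complexity of spherical $p$-spin models: A second moment approach,'' \emph{Ann. Probab.}, vol. 45, 2017.
\bibitem{Kivimae} P. Kivimae, ``The ground state energy and concentration of complexity in spherical bipartite models,'' \emph{Comm. Math. Phys.}, vol. 403, 2023.
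\bibitem{SubagII} E. Subag, ``TAP approach to multispecies spherical spin glasses II: The free energy of the pure models,'' \emph{Ann. Probab.}, vol. 51, 2023.
\bibitem{BS} E. Bates and Y. Sohn, ``Balanced multi-species spin glasses,'' preprint, 2025.
\bibitem{Pisier} G. Pisier, \emph{The Volume of Convex Bodies and Banach Space Geometry}. Cambridge Univ. Press, 1989.
\bibitem{Barak} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, and A. Potechin, ``A nearly tight sum-of-squares lower bound for the planted clique problem,'' \emph{SIAM J. Comput.}, vol. 48, 2019.
\bibitem{Gordon} Y. Gordon, ``Some inequalities for Gaussian processes and applications,'' \emph{Israel J. Math.}, vol. 50, 1985.
\bibitem{BLM} S. Boucheron, G. Lugosi, and P. Massart, \emph{Concentration Inequalities}. Oxford Univ. Press, 2013.
\bibitem{Janson} S. Janson, \emph{Gaussian Hilbert Spaces}. Cambridge Univ. Press, 1997.
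\bibitem{HHH} M. Horodecki, P. Horodecki, and R. Horodecki, ``Separability of mixed states: Necessary and sufficient conditions,'' \emph{Phys. Lett. A}, vol. 223, 1996.
\bibitem{GB} L. Gurvits and H. Barnum, ``Separable balls around the maximally mixed multipartite quantum states,'' \emph{Phys. Rev. A}, vol. 68, 2003.
\bibitem{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.
\bibitem{BY} Z. Bai and Y. Yin, ``Convergence to the semicircle law,'' \emph{Ann. Probab.}, vol. 16, 1988.
\bibitem{Shl} D. Shlyakhtenko, ``Random Gaussian band matrices and freeness with amalgamation,'' \emph{Int. Math. Res. Not.}, no. 20, 1996.
\bibitem{AZ} G. Anderson and O. Zeitouni, ``A CLT for a band matrix model,'' \emph{Probab. Theory Related Fields}, vol. 134, 2006.
\bibitem{ZS} K. \.Zyczkowski and H.-J. Sommers, ``Hilbert--Schmidt volume of the set of mixed quantum states,'' \emph{J. Phys. A}, vol. 36, 2003.
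\end{thebibliography}
\end{document}
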